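\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\SS{{\mathcal S}}
\def\W{{\mathcal W}}
\def\len{{\mathcal H}^1}
\def\ve{\varepsilon}
\def\db{\bar\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{\bf Existence of a Self-Similar Vortex Sheet for Kaden's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kaden's problem asks for the self-similar motion of a semi-infinite vortex sheet
whose initial strength is a power of the distance from its end. We prove that the
Birkhoff--Rott equation has such a solution, carried by a smooth embedded curve,
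for every similarity exponent $1/2<\mu<1$. This includes Kaden's value $\mu=2/3$.
There is no symmetry and no small parameter. The sheet is obtained as a limit of
single characteristics of regularized flows, and its smoothness is proved a posteriori.
\end{abstract}

\section{Introduction}

A vortex sheet in a planar ideal fluid is a curve $\Gamma\mapsto z(t,\Gamma)\in\C$,
parametrized by circulation, which moves according to the Birkhoff--Rott equation
\begin{equation}\label{BR}
\partial_t\bar z(t,\Gamma)=\frac1{2\pi i}\,{\rm p.v.}\!\int_0^\infty
\frac{d\Gamma'}{z(t,\Gamma)-z(t,\Gamma')}\,.
\end{equation}
In Kaden's problem the sheet initially occupies a half line:
\begin{equation}\label{ID}
z(0,\Gamma)=(a\Gamma)^{\mu/a},\qquad \tfrac12<\mu<1,\qquad a=2\mu-1 .
\end{equation}
Its strength at distance $x$ from the end is $\mu^{-1}x^{1-1/\mu}$. The case $\mu=2/3$,
considered by Kaden \cite{Ka} in 1931, models the sheet behind the tip of an
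elliptically loaded wing. The data are scale invariant, and one looks for a
solution of the form
\begin{equation}\label{SS}
z(t,\Gamma)=t^\mu Z(s),\qquad a\Gamma=t^ae^{-as},\qquad s\in\R .
\end{equation}
Then (\ref{BR})--(\ref{ID}) become
\begin{equation}\label{K}
\dot{\bar Z}(s)+\mu\bar Z(s)=\frac1{2\pi i}\,{\rm p.v.}\!\int_\R
\frac{e^{-as'}\,ds'}{Z(s)-Z(s')}\,,\qquad \lim_{s\to-\infty}e^{\mu s}Z(s)=1 .
\end{equation}
Solutions were computed by Pullin \cite{Pu}, see also \cite[Ch.~8]{Sa}. To our knowledge
their existence has not been proved for any $\mu$. We show in Theorem~\ref{t:main}
that for every $\mu\in(1/2,1)$ the problem (\ref{K}) is solved by a smooth embedded curve.

\begin{remark}{\rm
The theorem describes the sheet at every $\Gamma>0$. About the end $\Gamma\to0$ it says
that the curve stays bounded, does not accumulate on itself, and generates a flow of locally
finite energy which solves the Euler equations there as well. We do not prove that the curve
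winds infinitely often around a point, as Kaden's formal asymptotics predict.
Nor do we prove uniqueness.}
\end{remark}

Our starting point is the approach of Bressan and Shen \cite{BS} to self-similar
flows with distributed vorticity. They regard a profile as a fixed point of a composed map:
invert the Laplacian, then transport the inflowing vorticity along the characteristics of the
pseudo-velocity. They separate the far field and the spiral centers from the region in
between, and they supplement convergence in a weak norm by a separate regularity estimate.
We keep this scheme, but all the vorticity now enters along \emph{one} characteristic. With a
mollified kernel, a fixed point exists by Schauder's theorem. Removing the mollification
raises two difficulties.
\begin{itemize}
\item[(i)] The velocity is not uniformly bounded. The curves could lose compactness, fold onto
themselves, or collapse to a point vortex.
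\item[(ii)] A rectifiable limit curve is far from the chord-arc class in which the
regularity theory for (\ref{BR}) begins.
\end{itemize}
For (i) we use that a characteristic of an autonomous planar field cannot cross itself. This bounds the
circulation along suitable arcs, and the circulation controls $\int|\dot Z|^2$.
For (ii) we observe that the fluid on the right of the sheet has a positive minimum speed,
and we study the conformal map onto that side by a blow-up argument.

Section~\ref{s:2} sets up the approximations. Section~\ref{s:3} contains the a priori
bounds and the equations satisfied by the limit. In Section~\ref{s:4} the limit is shown to be
embedded and smooth, and the existence theorem is stated.

Classical solutions of (\ref{BR}) exist for a short time for analytic data \cite{SSBF}, and
globally for special data near the flat sheet \cite{DR}. Explicit logarithmic spirals are
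studied in \cite{CKO}. Delort's theorem \cite{De} gives weak solutions for sheets of one sign,
but does not show that the vorticity stays on a curve. The regularity theorems of Lebeau \cite{Le}
and Wu \cite{Wu} assume that the sheet is already a $C^{1,\alpha}$ or chord-arc curve.
Self-similar flows near radial ones were constructed by Elling \cite{El} and by Shao, Wei and
Zhang \cite{SWZ1}. Recently Choi \cite{Ch} and Hou, Qin, Song and Zhang \cite{HQSZ} obtained
self-similar weak solutions for large homogeneous data, in the same range of $\mu$ as here;
these works concern distributed vorticity. The closest result is that of Shao, Wei and Zhang
\cite{SWZ2}, who construct algebraic spiral sheets with $m$ symmetric branches for $m$ sufficiently
large, together with their behavior at the center. Kaden's problem is the case $m=1$.
We also borrow the vortex blob regularization \cite{Kr}, the symmetrization of Delort and Schochet
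\cite{De,Sc}, and Weiss's monotonicity formula \cite{We}, which we apply to the two-phase
problem of Alt, Caffarelli and Friedman \cite{ACF}.

\section{Setting of the problem}\label{s:2}

We identify $\R^2$ with $\C$ and write $z\times w={\rm Im}(\bar zw)$. The upper half plane is
$\HH$, and $B_r(z)$ is an open disc, with $B_r=B_r(0)$. Set
$$F(s)=e^{-as},\qquad \Gamma(s)=F(s)/a,\qquad \beta=a/\mu\in(0,1).$$
We call $s$ the label. To a positive measure $\omega$ we associate
$$W(z)=\frac1{2\pi i}\int\frac{d\omega(y)}{z-y},\qquad
\Psi(z)=\frac1{2\pi}\int\log\frac{|z-y|}{1+|y|}\,d\omega(y),\qquad V=W-\mu\bar z .$$
The velocity is $U=\overline W=i\nabla\Psi$, and $\overline V$ is the pseudo-velocity.

Let $\rho_n$ be a smooth radial probability density supported in $B_{1/n}$. Given a continuous
curve on $[-n,\infty)$, push $F\,ds$ forward by it, convolve with $\rho_n$, and compute the
velocity $U$. This field and its gradient are bounded by constants depending only on $n$. Then solve
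$\dot Z=U(Z)-\mu Z$ with $Z(-n)=e^{\mu n}$. For suitable $C_n,C_n'$ this defines a continuous self-map of
the convex set $\{|Z|\le C_n,\ |\dot Z|\le C_n'\}$, which is compact for locally uniform
convergence. By the Schauder--Tychonoff theorem it has a fixed point $Z_n$:
\begin{equation}\label{Zn}
\dot Z_n=U_n(Z_n)-\mu Z_n,\qquad Z_n(-n)=e^{\mu n}.
\end{equation}
Here $\omega_n=(Z_n)_\#(F\,ds)$, while $U_n,W_n,\Psi_n$ are generated by
$\tilde\omega_n=\rho_n*\omega_n$. The curve is not constant, since then $U_n(Z_n)$ would vanish.
It is not periodic, since the field has divergence $-2\mu$. Hence \emph{$Z_n$ is injective} and
$\dot Z_n\ne0$.

The kernel $k_n=\rho_n*(2\pi iz)^{-1}$ is odd, is bounded by $(2\pi|z|)^{-1}$, and equals
$(2\pi iz)^{-1}$ for $|z|\ge1/n$. For $g,\eta\in C_c^\infty$, with $\eta$ real, we have
\begin{gather}
\int gW_n\,d\omega_n=\frac12\iint k_n(z-y)\bigl(g(z)-g(y)\bigr)\,d\omega_n(z)\,d\omega_n(y),\label{sym}\\
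\int(a\eta+\mu z\cdot\nabla\eta)\,d\omega_n-F(-n)\,\eta(e^{\mu n})=\int U_n\cdot\nabla\eta\,d\omega_n .\label{weak}
\end{gather}
Consider an arc $Z_n([s_1,s_2])$. Let $\Theta(y)$ be the increment of $\arg(Z_n-y)$ along it,
and let $[\,\cdot\,]$ denote other increments. Multiplying (\ref{Zn}) by $\dot Z_n$ and by $i\dot Z_n$ gives
\begin{gather}
\A_n(s_1,s_2):=\int_{s_1}^{s_2}|\dot Z_n|^2ds=\frac1{2\pi}\int\Theta\,d\tilde\omega_n
-\frac\mu2\bigl[|Z_n|^2\bigr],\label{act}\\
\bigl[\Psi_n(Z_n)\bigr]=-\mu\int_{s_1}^{s_2}Z_n\times dZ_n .\label{lev}
\end{gather}
We call $\A_n$ the action. An arc of diameter $d$ has action at least $d^2/(s_2-s_1)$.

A simple arc is \emph{exposed} if both its ends lie on the boundary of a compact convex set containing it.
The outer normal rays at the ends, together with an arc of a large circle, complete it to a Jordan curve. Therefore
\begin{equation}\label{exp}
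|\Theta(y)|\le6\pi\qquad\hbox{for every exposed arc and every $y$ not on it.}
\end{equation}
Every simple arc has an exposed subarc of the same diameter, namely one joining two points that realize the diameter.

We shall use the following classical facts. A \emph{dendrite} is a locally connected
continuum containing no Jordan curve.
\begin{itemize}
\item[\bf (F1)] (Beurling's estimate \cite{GM}.) Let $u$ be subharmonic, with $u\le M$ on $B_d(z)$ and
$u\le m$ on a continuum joining $B_r(z)$ to $\partial B_d(z)$. Then
$u\le m+C(M-m)_+\sqrt{r/d}$ on $B_r(z)$.
\item[\bf (F2)] (Plemelj's formula \cite[Ch.~8]{To}.) Let $2i\db h=\lambda$ be a finite measure supported on a
continuum of finite length. At $\len$-a.e.\ point the continuum has a unit tangent $\tau$, the measure has a
finite density $\dot\lambda$, and $h$ has nontangential limits $h_+,h_-$ from the right and from the left, with
$h_+-h_-=\dot\lambda\,\bar\tau$.
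\item[\bf (F3)] (\cite{Wh}.) A nondegenerate continuum has at least two non-cut points, and is an arc if it has only two.
A non-cut point of a dendrite has arbitrarily small connected neighborhoods with one-point boundary.
\item[\bf (F4)] (\cite[Ch.~2, 6]{Po}.) Let $T\ni\infty$ be a dendrite of locally finite length in $\C$. A conformal map
$f:\HH\to\C\setminus T$ extends continuously to the boundary, and exactly the cut points of $T$ have several preimages.
Near points where $f$ is finite, $f'$ is in the Hardy class $H^1$. Null sets of $\R$ correspond to null sets of $T$, and $f$ preserves
nontangential approach almost everywhere.
\end{itemize}

\section{Preliminary lemmas}\label{s:3}

Constants may depend on $\mu$, but never on $n$, which is taken sufficiently large.

\subsection{A priori bounds.}

\begin{lemma}\label{l:far}
(i) There is $R_0$ such that $\omega_n(B_R)\le CR^\beta$ for $R\ge R_0$.

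(ii) For every $\ve>0$ there is $s_\ve$ such that $|e^{\mu s}Z_n(s)-1|\le\ve$ for $-n\le s\le s_\ve$.

(iii) On each half line $[s_0,\infty)$ the $Z_n$ are uniformly bounded and equicontinuous.
\end{lemma}

{\bf Proof. 1.} Let $\omega_n^0$ be the image of $F\,ds$ on $[-n,\infty)$ under $s\mapsto e^{-\mu s}$. It satisfies
(\ref{weak}) with zero right hand side, and $\omega_n^0(B_R)=\min\{R^\beta,e^{an}\}/a$. Set
$$M(R)=R^{-\beta}\int\eta(z/R)\,d(\omega_n-\omega^0_n),\qquad A(R)=\sup_{r\ge R}r^{-\beta}\omega_n(B_r).$$
Apply (\ref{weak}) to $\eta(\cdot/R)$ and symmetrize by (\ref{sym}). Since $\beta<1$, this gives
$|RM'(R)|\le C_\eta A(R)^2R^{\beta-2}$. As $M(\infty)=0$ and $A$ is nonincreasing,
\begin{equation}\label{close}
|M(R)|\le C_\eta A(R)^2R^{\beta-2}.
\end{equation}
Choosing $\eta\ge1_{B_1}$ we get $A\le C+CA^2R^{\beta-2}$. The function $A$ is continuous and vanishes at infinity,
so (i) follows.

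{\bf 2.} Let $R\ge R_0$. For an arc in $\bar B_R$ one has $|\Theta(y)|\le CR/|y|$ when $|y|\ge2R$. By (i), (\ref{act}) and (\ref{exp}),
\begin{equation}\label{expR}
\A_n\le CR^\beta-\tfrac\mu2\bigl[|Z_n|^2\bigr]\qquad\hbox{for every exposed arc in }\bar B_R .
\end{equation}
Applying this to an exposed subarc of full diameter, we obtain
\begin{equation}\label{hol}
\diam Z_n(I)\le C\bigl(|I|R+\sqrt{|I|R^\beta}\,\bigr)\qquad\hbox{if }Z_n(I)\subset\bar B_R .
\end{equation}
Moreover, outward motion is slow:
\begin{equation}\label{out}
s'<s'',\quad|Z_n(s')|\le R'<R\le|Z_n(s'')|\quad\Longrightarrow\quad(R-R')^2\le CR^\beta(s''-s').
\end{equation}
Indeed, let $s_2$ be the first time after $s'$ when $|Z_n|=R$, and let $s_1\in[s',s_2]$ maximize the distance
from $Z_n(s_2)$. The arc between them is exposed, has diameter at least $R-R'$, and has $[|Z_n|^2]\ge0$.

{\bf 3.} Put $R=\max\{|Z_n(s)|,R_0\}$. By (\ref{out}) the labels in $[s,s+1]$ lie in $B_{CR}$. By (i),
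\begin{equation}\label{crude}
F(s)\le C\max\{|Z_n(s)|,R_0\}^\beta .
\end{equation}
Now take any $s_k\to-\infty$ and $n=n_k\ge-s_k$. Then $R_k=|Z_n(s_k)|\to\infty$. Fix $\ve,L>0$ and let $k$ be large.
By (\ref{out}) the labels in $[s_k,s_k+L]$ lie in $B_{(1+\ve)R_k}$. No label $s'<s_k$ lies in $B_{(1-\ve)R_k}$,
since (\ref{crude}) would give $s_k-s'\le C\log R_k$, contradicting (\ref{out}). In particular
$e^{\mu n}\ge(1-\ve)R_k$. Thus
$$\omega_n(B_{(1-\ve)R_k})\le\Gamma(s_k)\le(1-e^{-aL})^{-1}\omega_n(B_{(1+\ve)R_k}),$$
and (\ref{close}) shows that $R_ke^{\mu s_k}\to1$. By (\ref{hol}), the labels in $[s_k,s_k+\ve]$ place a mass at least
$c\ve R_k^\beta$ within distance $C\ve R_k$ of $Z_n(s_k)$. By (\ref{close}) again, $Z_n(s_k)/R_k$ must approach
the positive axis. This proves (ii).

{\bf 4.} Fix a large $R$ and define $s_R$ by $e^{-\mu s_R}=R/2$. Let $s_1$ be the last time before $s_R$ when $|Z_n|=R$.
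By (ii), $s_R-s_1\le C$ and $\A_n(s_1,s_R)\ge cR^2$. If the curve reached $\partial B_R$ again, at a first
time $s_2>s_R$, the arc between $s_1$ and $s_2$ would be exposed, and (\ref{expR}) would give $cR^2\le CR^\beta$.
So $Z_n$ remains in $B_R$ after $s_1$. With (\ref{hol}) this proves (iii). \qed

\begin{lemma}\label{l:steps}
For each $s_0$ there is $C$ such that, for all $s\ge s_0$,
\begin{gather}
|\Psi_n(Z_n(s))|\le C(1+s-s_0),\label{Pb}\\
\A_n(s_0,s)\le C(1+s-s_0)\,d^{-2}\qquad\hbox{whenever }\ \diam Z_n([s,\infty))>d>0.\label{Ab}
\end{gather}
\end{lemma}

{\bf Proof. 1.} Take $R$ so large that the last time $t_0$ when $|Z_n|=R$ is less than $s_0$. Given $S\ge s$, define
$t_{k+1}\in[t_k,S]$ as a time maximizing $|Z_n-Z_n(t_k)|$, and call $d_k$ the maximum. The $t_k$ increase to $S$,
possibly in finitely many steps. Each $Z_n(t_k)$ lies on the boundary of a disc containing $Z_n([t_k,S])$, so all the
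arcs $Z_n([t_k,t_{k+1}])$ are exposed. By (\ref{expR}),
\begin{equation}\label{step}
\A_n(t_k,t_{k+1})\le C,\qquad d_k^2\le C(t_{k+1}-t_k).
\end{equation}
If $\diam Z_n([s,S])>d$, then $d_k\ge d/2$ for all steps beginning before $s$. There are at most
$C(1+s-s_0)d^{-2}$ of them, which gives (\ref{Ab}).

{\bf 2.} Now take $S=s$. By (\ref{exp}), the $k$-th arc and its chord enclose a signed area $O(d_k^2)$. This arc
lies within distance $2d_k$ of $Z_n(s)$, so it contributes $O(d_k^2)$ to $\int(Z_n-Z_n(s))\times dZ_n$.
By (\ref{lev}) and (\ref{step}),
$$|\Psi_n(Z_n(s))-\Psi_n(Z_n(t_0))|\le C(1+s-t_0)\qquad(s\ge t_0).$$
The $\Psi_n$ are locally bounded above and bounded in $L^1_{loc}$. The arc $Z_n([t_0,t_0+1])$ has diameter at least $c>0$.
By (F1), $\Psi_n$ cannot tend to $-\infty$ uniformly on it. So $\Psi_n(Z_n(t_0))$ is bounded, and (\ref{Pb}) follows. \qed

\subsection{The limit curve.}

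Along a subsequence, $Z_n\to Z$ locally uniformly on $\R$, and $e^{\mu s}Z(s)\to1$ as $s\to-\infty$. From now on
$\omega=Z_\#(F\,ds)$, and $W,\Psi,V$ are its fields. We have $\omega_n\rightharpoonup\omega$ and $\Psi_n\to\Psi$ in $L^1_{loc}$.
Let $z_n$ be a limit point of $Z_n(s)$ as $s\to\infty$. We may assume that $z_n\to z_*$.

\begin{lemma}\label{l:lim}
The measure $\omega$ has no atoms, $W\in L^2_{loc}$, $Z\in H^1_{loc}(\R)$, and
\begin{equation}\label{level}
\Psi(Z(s_2))-\Psi(Z(s_1))=-\mu\int_{s_1}^{s_2}Z\times dZ .
\end{equation}
The distribution $\M=i\db(W^2)-\mu\bar z\,\omega$ satisfies
\begin{equation}\label{M}
\dv\overline\M=-a\omega,\qquad\langle\M,g\rangle=\int g(Z)\,F\,d\bar Z\quad\hbox{for }g\in C_c^\infty(\C\setminus\{z_*\}).
\end{equation}
\end{lemma}

{\bf Proof. 1.} For convergent sequences of subharmonic functions one has
$\Psi(Z(s))\ge\limsup\Psi_n(Z_n(s))$. By (\ref{Pb}), $\omega$ has locally finite logarithmic energy. So it has no atoms, and
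$W\in L^2_{loc}$. In particular $Z$ is not constant on any interval. Then (\ref{Ab}) bounds $Z_n$ in $H^1_{loc}$.

By (\ref{lev}) we may assume that $\Psi_n(Z_n)$ converges locally uniformly to a function $\ell$ with
$d\ell=-\mu Z\times dZ$. We know that $\Psi(Z)\ge\ell$. Let $I$ be a short interval around $s$, and apply (F1) to $\Psi_n$ and
the continuum $Z_n(I)$. In the limit, $\Psi\le\sup_I\ell+C_I\sqrt r$ on $B_r(Z(s))$. Hence $\Psi(Z)=\ell$.

{\bf 2.} As there are no atoms, the right hand side of (\ref{sym}) converges to
$$\frac1{4\pi i}\iint\frac{g(z)-g(y)}{z-y}\,d\omega\,d\omega=-i\int W^2\,\db g\,dA .$$
The equality follows by expanding $W^2$ in partial fractions. By (\ref{Zn}), therefore,
$\langle\M,g\rangle=\lim\int g(Z_n)F\,d\bar Z_n$. Integration by parts gives the first identity in (\ref{M}).
If $g$ vanishes on $B_{2d}(z_*)$, then (\ref{Ab}) applies at every $s$ with $g(Z_n(s))\neq0$. Since $F$ decays
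exponentially, large labels contribute uniformly little, and we can pass to the limit. \qed

Suppose that an arc $Z_n([s_1,s_2])$ and its chord form a Jordan curve, with interior $J$, inside a fixed disc.
If the chord has length at most $\delta$, then (\ref{act}) gives
\begin{equation}\label{loop}
\A_n(s_1,s_2)=\pm\,\tilde\omega_n(J)+o(1)\qquad\hbox{as $n\to\infty$ and then $\delta\to0$.}
\end{equation}
The sign is the orientation of the curve. Indeed, the chord subtends an angle at most $\pi$ from any point, and
$O(\sqrt\delta)$ from points at distance more than $\sqrt\delta$, while $\omega$ has no atoms.

For $S\in\R$ set $T_S=Z((-\infty,S])\cup\{\infty\}$.

\begin{lemma}\label{l:tree}
If $Z(s_1)=Z(s_2)$, the loop $Z([s_1,s_2])$ has zero winding number about every point not on it.
Each $T_S$ is a dendrite.
\end{lemma}

{\bf Proof.} Splitting the loop, we may assume that $Z\ne z_0:=Z(s_1)$ on $(s_1,s_2)$. Take the component of
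$\{s:Z_n(s)\notin\bar B_\rho(z_0)\}$ containing $(s_1+s_2)/2$. The corresponding arc and its chord form a Jordan curve.
Letting $n\to\infty$ and then $\rho\to0$, we see that the winding number of the loop does not change sign. Its integral
is $\frac12\int Z\times dZ$, which vanishes by (\ref{level}). So the winding number is zero.

It follows that, for $y,y'\notin T_S$, the function $(z-y)/(z-y')$ has a continuous logarithm on $T_S$. By Eilenberg's
criterion \cite{Wh}, $T_S$ does not separate $y$ from $y'$. Since $T_S$ has zero area, it contains no Jordan curve. \qed

Each point $y$ of $Z(\R)$ is thus joined to $\infty$ by a unique arc $[\infty,y]$ in $Z(\R)$. We orient the tangent $\tau$
away from $\infty$, and call $m(z)=\omega\{y:z\in[\infty,y]\}$ the mass beyond $z$.

\begin{lemma}\label{l:jump}
Let $O$ be a disc such that $Z(\R)\cap O\subset T_S$. Then $\Psi$ is continuous in $O$. At $\len$-a.e.\ point
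$z=Z(s)\in O$, $s\le S$, the density $\gamma$ of $\omega$ and the limits $V_\pm$ satisfy
\begin{equation}\label{jump}
\gamma\ge\frac{F(s)}{|\dot Z(s)|}>0,\qquad V_\pm\,\tau=\frac{am}\gamma\pm\frac\gamma2 .
\end{equation}
Moreover, there is a real function $\phi\in BV_{loc}(O)$ such that $2\partial\phi=W$ off $T_S$, $\phi_--\phi_+=m$ a.e.\ on $T_S$, and
\begin{equation}\label{hopf}
\db(V^2)=2a\,\partial\phi-aW-2\mu V\qquad\hbox{in }O.
\end{equation}
\end{lemma}

{\bf Proof.} By (\ref{level}), $\Psi$ is continuous on $T_S\cap O$, hence in $O$ by the continuity principle for potentials.

Let $g\in C_c^\infty(O)$ and $G(y)=\int_{[\infty,y]}g\,d\bar z$, a bounded function. By Lemma~\ref{l:tree},
$\int_{-\infty}^sg(Z)\,d\bar Z=G(Z(s))$. Integrating by parts,
$$\int g(Z)F\,d\bar Z=a\int G\,d\omega=\int g\,d\nu,\qquad \nu:=am\,\bar\tau\,\len|_{T_S}.$$
Likewise $\dv\bar\nu=-a\omega$ in $O$. By (\ref{M}), $\M-\nu$ is supported at $z_*$ and is divergence free. It is the sum of a
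measure and a derivative of an $L^1$ function, so it is a multiple of the Dirac mass, and therefore zero. Thus
\begin{equation}\label{W2}
2i\db W=\omega,\qquad 2i\db(W^2)=2(\nu+\mu\bar z\,\omega).
\end{equation}
By (F2), $V_+-V_-=\gamma\bar\tau$ and $V_+^2-V_-^2=2am\bar\tau^2$. By the area formula, almost every point of $T_S$ is the image of a label where $\dot Z$
exists and is not zero. At such a point the inequality in (\ref{jump}) is immediate, and the formula for $V_\pm$ follows.

Finally, ${\rm Im}\,\db(W-i\nu/a)=0$, so $W-i\nu/a=2\partial\phi$ with $\phi$ real. By (\ref{W2}), $\db(V^2)=-i\nu-2\mu V$,
which is (\ref{hopf}). \qed

\subsection{Estimates on the conformal map.}

Let $O$ be as in Lemma~\ref{l:jump}, and let $f:\HH\to\C\setminus T_S$ be conformal. We write $\zeta=\xi+iy$, and work near an open interval
$I\subset\R$ with $f(I)\subset O$. Define
$$\varphi=\phi\circ f-\tfrac\mu2|f|^2,\qquad Q=-V(f)\,f'=-2\partial_\zeta\varphi .$$
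By (\ref{jump}) the boundary values of $Q$ are real.

\begin{lemma}\label{l:conf}
(i) If the boundary values of $Q$ are in $L^1(I)$, then $\phi\circ f$ extends continuously to $I$.

(ii) If in addition $Q\ge c|f'|$ a.e.\ on $I$, with $c>0$, then near each point $\xi_0\in I$ the derivative $f'$ is bounded and
$Q$ is $C^{3/4}$ up to the boundary. Moreover $Q(\xi_0)>0$ and $\liminf_{\zeta\to\xi_0}|V(f(\zeta))|\ge c$.
\end{lemma}

{\bf Proof. 1.} The function $\Phi=(\phi-i\Psi)\circ f$ is holomorphic, with $\Phi'=W(f)f'$. By (\ref{level}) and
Lemma~\ref{l:tree}, ${\rm Im}\,\Phi$ is locally absolutely continuous on $I$, with derivative $\mu\,f\times f'$. By Kolmogorov's theorem,
$\Phi'$ is locally in $H^p$ for $p<1$. Its boundary values are locally integrable, so it is locally in $H^1$ by Smirnov's theorem. This proves (i).
It also shows that $\varphi$ is locally absolutely continuous on $I$, with $\partial_\xi\varphi=-Q$ and $\partial_y\varphi=0$.
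Extending $\varphi$ and $|f'|$ evenly across $I$, we have
\begin{equation}\label{neu}
\Delta\varphi=-2\mu|f'|^2 .
\end{equation}

{\bf 2.} Let $I_r$ and $D_r$ be the interval and the upper half disc of radius $r$ centered at a point of a compact subinterval of $I$.
Put $d(r)=\diam f(D_r)$. In the sums below, $j\ge0$ and $2^jr$ is less than a fixed small radius.

Under the assumption in (ii), $\varphi$ is monotone on $I$ and $\osc_{I_r}f\le C\osc_{I_r}\varphi$. By monotonicity, the last oscillation is
bounded by a constant times the mean oscillation of $\varphi$ on $I_{2r}$. The mean oscillation of $\log|\cdot-w|$ on $I_{2r}$ is at most
$C\min\{1,r/{\rm dist}(w,I_r)\}$, and $\int_{D_r}|f'|^2\le\pi d(r)^2$. Hence (\ref{neu}) and the Poisson formula give, respectively,
$$\osc_{I_r}f\le Cr+C\sum_j2^{-j}d(2^jr)^2,\qquad d(r)\le Cr+C\sum_j2^{-j}\osc_{I_{2^jr}}f .$$
Since $f$ is continuous, $d(r)^2\le\ve d(r)+C_\ve r^2$ for every $\ve>0$. Therefore
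$$d(r)\le C_\ve\,r\log(1/r)+C\ve\sum_j(j+1)2^{-j}d(2^jr).$$
Fix $\alpha<1$ and take $\ve$ small. This inequality bounds $\sup_r d(r)/\max\{r,\delta\}^\alpha$ independently of $\delta>0$. So
$|f'|\le Cy^{\alpha-1}$ for every $\alpha<1$. By (\ref{neu}), $\varphi\in W^{2,8}_{loc}$ and $Q\in C^{3/4}$.
Since $f'$ is locally in $H^1$ and $|f'|\le Q/c$ on $I$, it is locally bounded, and
$\limsup_{\zeta\to\xi_0}|f'|\le Q(\xi_0)/c$.

{\bf 3.} It remains to show that $Q(\xi_0)>0$. Suppose $\xi_0=0$ and $Q(0)=0$. Then $|f'|\le C|\xi|^{3/4}$ on $I$. By the Poisson--Jensen
inequality, $|f'|\le C|\zeta|^{3/4}$ near $0$. Thus $|\db Q|\le C|\zeta|^{3/2}$ by (\ref{neu}), and $Q=b\zeta+O(|\zeta|^2)$.
As $Q\ge0$ on $I$, we have $b=0$. Repeating the argument gives $|f'|\le C|\zeta|^2$. This contradicts Koebe's bound
$|f'(iy)|\ge c'y$. \qed

For points $\zeta_k=\xi_k+iy_k\in\HH$ we consider the rescaled maps
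\begin{equation}\label{fk}
f_k(\zeta)=i+\frac{f(\xi_k+y_k\zeta)-f(\zeta_k)}{y_kf'(\zeta_k)}\,.
\end{equation}
Let $\SS g=-\frac1\pi\,{\rm p.v.}\int(z-w)^{-2}g(w)\,dA(w)$ be the Beurling transform, so that $\db\SS=\partial$.

\begin{lemma}\label{l:blow}
In the setting of Lemma~\ref{l:conf}(ii), assume that $\phi$ is bounded on $O$. Then
\begin{equation}\label{rep}
V^2=2a\,\SS(\phi1_O)+h,\qquad h\in C^{1/2}_{loc}(O).
\end{equation}
If $\zeta_k\to\xi_0\in I$, the $f_k$ are precompact for uniform convergence on bounded subsets of $\overline\HH$. They converge to the identity
if $|V(f(\zeta_k))|\to\infty$, or if $\phi$ has a limit at $f(\xi_0)$.
\end{lemma}

{\bf Proof.} By (\ref{hopf}), $\db h=-aW-2\mu V\in L^2$. So $V^2\in L^p_{loc}$ for all finite $p$, and then $h\in W^{1,4}_{loc}$.

Let $d={\rm dist}(z,T_S)$. Since $\phi$ is harmonic on $B_d(z)$, formula (\ref{rep}) gives
$$\osc_{B_{d/2}(z)}V^2\le Cd^{1/2}+C\sum_{j\ge0}2^{-j}\osc_{O\cap B_{2^jd}(z)}\phi .$$
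By Koebe's theorem it follows that, near $\xi_0$,
\begin{equation}\label{bloch}
|V^2(f(\zeta))-V^2(f(\zeta'))|\le C\bigl(1+{\rm dist}_{hyp}(\zeta,\zeta')\bigr).
\end{equation}
Now $f'=-Q/V(f)$, where $Q$ is continuous and positive and $|V(f)|$ is bounded below. Therefore
$|f_k'(\zeta)|^2\le C(1+{\rm dist}_{hyp}(\zeta,i))$, which gives equicontinuity up to the boundary. In either of the two cases,
$V^2(f(\xi_k+y_k\zeta))/V^2(f(\zeta_k))\to1$ locally uniformly in $\HH$, and so $f_k'\to1$. \qed

\section{Construction of an exact solution}\label{s:4}

\subsection{The curve is embedded.}

The next two proofs use the same construction. Let $s'>S$ and $Z(s')\notin T_S$. Draw a shortest segment from $Z_n(s')$ to
$Z_n([-n,S])$, ending at $Z_n(s_1)$, and suppose that $s_1<S$. Let $s_2\in(S,s']$ be the first time after $S$ when $Z_n$ meets this segment.
Then $Z_n([s_1,s_2])$ and its chord form a Jordan curve, which we call the \emph{return loop}. The earlier arc $Z_n([-n,s_1))$ does
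not meet the loop and starts far away, so it lies outside. Hence the loop is negatively oriented if the segment arrives
at $Z_n(s_1)$ from the right of the curve.

\begin{lemma}\label{l:inj}
The map $Z$ is injective.
\end{lemma}

{\bf Proof.} It suffices to show that every $T_S$ is an arc with ends $\infty$ and $Z(S)$. Indeed, if then $Z(s_1)=Z(s_2)$,
the arcs $T_s$ with $s_1\le s\le s_2$ coincide, and $Z$ is constant on $[s_1,s_2]$, which is impossible.
By (F3), we must rule out a non-cut point $p\ne\infty,Z(S)$ of $T_S$. Suppose there is one. Choose a point $z_0\in T_S$ which separates $p$ from
$\infty$ and from $Z(S)$.

{\bf 1.} We claim that $Z(\R)\cap O\subset T_S$ for a small disc $O$ centered at $p$. Otherwise there are points $Z(s')\notin T_S$
arbitrarily near $p$. Form the return loop. Since $Z_n(s_1)$ is near $p$, the curve $Z_n$ passes near $z_0$ both before $s_1$ and between $s_1$ and $S$.
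Hence $\A_n(s_1,S)\ge c_0$, with $c_0>0$ independent of $s'$.

For small $\rho$ and large $n$, consider the maximal subarc of $Z_n$ outside $\bar B_\rho(z_0)$ which contains the label $s_1$. Its labels are less than $S$, and its action
is bounded below. With its chord it forms a Jordan curve, which is positively oriented by (\ref{loop}). By Lemma~\ref{l:tree},
$\arg(z-Z(s'))$ has a continuous branch on $T_S$ away from $\infty$. So for small $\rho$ the point $Z_n(s')$ is outside this Jordan curve.
The shortest segment therefore arrives at $Z_n(s_1)$ from the right, and the return loop is negatively oriented.
By (\ref{loop}) its action is $o(1)$ as $Z(s')\to p$. This contradicts $\A_n(s_1,S)\ge c_0$.

{\bf 2.} Lemma~\ref{l:jump} now applies in $O$. By (F3) and Step 1, $m(z)\to0$ as $z\to p$. We claim that, at a.e.\ point $z=Z(s)\in O$ with $s\le S$,
\begin{equation}\label{speed}
|\dot Z(s)|\le C(\gamma+|V_+|).
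\end{equation}
Let $r=\delta|\dot Z(s)|$ with $\delta$ small. For large $n$, the arc $Z_n([s,s+\delta])$ lies in $B_{2r}(z)$ and has an exposed subarc of
diameter at least $r/2$. The action of this subarc is at least $r^2/4\delta$, and equals $\int(U_n-\mu Z_n)\cdot dZ_n$. By (\ref{exp}), the vorticity in $B_{4r}(z)$
contributes at most $C\omega_n(B_{5r}(z))$ to this integral. The remaining part of the field is a gradient on $B_{2r}(z)$, so it contributes at most $4r$ times its supremum.
Compare this supremum with $V$ at the point $z-ir\tau$, and let $n\to\infty$. We obtain
$$|\dot Z(s)|\le C\Bigl(|V(z-ir\tau)|+\frac{\omega(B_{6r}(z))}r+r\int_{|w-z|>3r}\frac{d\omega(w)}{|w-z|^2}+r\Bigr).$$
Letting $r\to0$ gives (\ref{speed}).

By (\ref{jump}) and (\ref{speed}), $F(S)\le\gamma|\dot Z|\le C(\gamma^2+m)$. After shrinking $O$, we thus have $\gamma\ge c>0$ and $am\le\gamma^2/4$, so that
$$\gamma/4\le\pm V_\pm\tau\le\gamma .$$

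{\bf 3.} The point $p$ has a single preimage $\xi_0$ under $f$. As $\xi$ increases, $f(\xi)$ moves in the direction $-\tau$ along the right side of $T_S$ and in the
direction $\tau$ along the left side. Hence $Q\ge\frac c4|f'|$ a.e.\ near $\xi_0$. Also $Q$ is integrable there, because $\gamma$ is. By Lemma~\ref{l:conf}, $\phi$ has
a limit at $p$. By Lemma~\ref{l:blow}, all rescalings (\ref{fk}) with $\zeta_k\to\xi_0$ converge to the identity.

However, by (F3) there are cut points tending to $p$. Each has two preimages $\xi_k<\xi_k'$, and these tend to $\xi_0$.
Taking $y_k=\xi_k'-\xi_k$ we get $f_k(0)=f_k(1)$, a contradiction. \qed

\begin{lemma}\label{l:tail}
The set $\Lambda$ of limit points of $Z(s)$ as $s\to+\infty$ does not meet $Z(\R)$.
\end{lemma}

{\bf Proof. 1.} Suppose $z_0=Z(s_0)\in\Lambda$. We claim that $Z(s)\in\Lambda$ for all $s>s_0$. Since $\nabla\Psi\in L^2_{loc}$,
the Courant--Lebesgue lemma gives radii $\rho\to0$ for which $\osc_{\partial B_\rho(z_0)}\Psi\to0$. The maximal subarc of $Z$ outside $\bar B_\rho(z_0)$ containing the label $s$
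has both ends on this circle. With its chord it forms a Jordan curve, and the enclosed area tends to zero by (\ref{level}).
If $Z(s)\notin\Lambda$, however, there are two fixed discs near $Z(s)$, on opposite sides of the curve and disjoint from it. One of them is enclosed, a contradiction.

{\bf 2.} Fix $s\ge s_0$ and $\ve>0$. Take $S=s+1$, and choose $s'>S$ with $Z(s')$ very close to $Z(s)$. By injectivity, the return loop has $|s_1-s|<\ve$.
The labels less than $s-\ve$ lie outside the loop, at a distance from it which is bounded below as $n\to\infty$. So (\ref{loop}) gives
$\A_n(s+\ve,s+1)\le\Gamma(s-\ve)+o(1)$. In the limit,
$$\int_s^{s+1}|\dot Z|^2\le\Gamma(s)\qquad\hbox{for all }s\ge s_0 .$$
Hence $Z([s_0,\infty))$ has finite length, and $\Lambda$ is a single point. This contradicts Step 1. \qed

\subsection{Regularity estimates.}

Fix $s_0\in\R$, and put $z_0=Z(s_0)$, $F_0=F(s_0)$, $S=s_0+1$. By the last two lemmas, a small disc $O$ centered at $z_0$ meets the closure of $Z(\R)$ only in a part of the
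Jordan arc $Z([s_0-1,s_0+1])$. There $am=F$, and (\ref{jump}) gives
\begin{equation}\label{fast}
V_+\tau=\frac F\gamma+\frac\gamma2\ge\sqrt{2F},\qquad|V_-|\le V_+\tau,\qquad
\int V_+\tau\,d\len\le\int\Bigl(|\dot Z|^2+\frac F2\Bigr)ds<\infty,
\end{equation}
the integrals being taken over this part of the arc. Near $z_0$, call $E_+$ and $E_-$ the right and the left side of the curve.
By Lemma~\ref{l:conf}(i), $\phi$ is continuous up to the curve from each side, and its jump is $\Gamma(s)$. After shrinking $O$ it is bounded.

Let $\xi_0$ be the preimage of $z_0$ on the right side. Lemmas~\ref{l:conf}(ii) and \ref{l:blow} apply near $\xi_0$, and
\begin{equation}\label{min}
\liminf_{z\to z_0,\ z\in E_+}|V(z)|^2\ge2F_0 .
\end{equation}

\begin{lemma}\label{l:flat}
On an interval around $\xi_0$ the three-point condition
\begin{equation}\label{3p}
\diam f([\xi,\xi'])\le C|f(\xi)-f(\xi')|
\end{equation}
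holds. Moreover $y|f''/f'|\to0$ as $y\to0$, uniformly for $\xi$ in this interval.
\end{lemma}

{\bf Proof.} We study the limits of the maps (\ref{fk}) as $y_k\to0$. Since $s_0$ is arbitrary, we may assume that $\zeta_k\to\xi_0$. We first show that each limit is injective on $\R$,
and then that it is the identity. By Lemma~\ref{l:blow}, only the case where $V(f(\zeta_k))$ is bounded has to be considered. Then $|f'(\zeta_k)|$ is bounded above and below.

{\bf 1.} {\it The limit problem.} Let $z_k=f(\xi_k)$ and $q=Q(\xi_0)$. Rescale the plane by $z\mapsto(z-z_k)/y_k$. Along a subsequence, $(f(\xi_k+y_k\zeta)-z_k)/y_k$ converges to a
Lipschitz conformal map $\tilde f$ of $\HH$ onto a domain $E$. It differs from the limit of $f_k$ by an affine map. Set
$$\psi_k(z)=y_k^{-1}\bigl(\Psi(z_k+y_kz)-\Psi(z_k)\bigr)+\mu\,z_k\times z .$$
By (\ref{rep}), $V^2$ is locally in BMO. So the subharmonic functions $\psi_k$ are bounded in $W^{1,4}_{loc}$. A subsequence converges to a function $\psi$,
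locally uniformly and in $W^{1,2}_{loc}$. The rescaled $V$ converge to $\tilde V=-2i\partial\psi$, and $\tilde V^2\in{\rm BMO}$.

The function equal to ${\rm Im}\,f^{-1}$ on $E_+$ and to zero elsewhere has gradient of modulus $|V|/|Q|$ on $E_+$. Its Laplacian is the measure $f_\#d\xi$. Hence the rescaled version of this measure
is locally uniformly bounded. As $f'$ is bounded, so is the length of the rescaled curves. For each $R$, they therefore have a bounded number of subarcs in $B_{2R}$ that meet $B_R$.
By (\ref{level}), $\psi_k$ varies by $O(y_k)$ on each of them.

Thus the curves converge to a closed set $K$ of zero area. Locally $K$ is a finite union of arcs, on each of which $\psi$ is constant, and all components of $K$ are unbounded.
The function $\psi$ is harmonic off $K$, and $E$ is a component of $\C\setminus K$. The rescaled $1_{E_-}$ converge to a function $\chi$ with values in $\{0,1\}$, locally constant off $K$.
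From (\ref{hopf}), (\ref{min}) and the definition of $Q$,
\begin{equation}\label{lim}
\db(\tilde V^2)=2F_0\,\partial\chi,\qquad|\tilde V|^2\ge2F_0\ \hbox{ where }\chi=0,\qquad
\chi=0,\ \ \tilde V(\tilde f)=-q/\tilde f'\ \hbox{ on }E .
\end{equation}

{\bf 2.} {\it Rescalings about a fixed point.} Fix $\xi\in\R$, and normalize so that $\tilde f(\xi)=0$ and $\psi(0)=0$. Then $\psi=0$ on $K\cap B_{r_0}$ for some $r_0\in(0,\infty]$.
With $\lambda=2F_0(1-\chi)$, define for $r<r_0$
$$H(r)=r^{-3}\int_{\partial B_r}\psi^2,\qquad\W(r)=r^{-2}\int_{B_r}(|\nabla\psi|^2+\lambda)-H(r).$$
Testing the first equation in (\ref{lim}) with radial fields gives
$r\int_{\partial B_r}(|\nabla\psi|^2-2\psi_r^2+\lambda)=2\int_{B_r}\lambda$ for a.e.\ $r$. Since $\psi\Delta\psi=0$, we also have
$\int_{B_r}|\nabla\psi|^2=\int_{\partial B_r}\psi\psi_r$. These yield Weiss's identities
\begin{equation}\label{weiss}
\W'=2r^{-2}\int_{\partial B_r}\Bigl(\psi_r-\frac\psi r\Bigr)^2,\qquad
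\W=\frac r2H'+r^{-2}\int_{B_r}\lambda .
\end{equation}
The BMO bound implies $H\le C(1+|\log r|)$. So the monotone function $\W$ stays bounded as $r\to0$, and also as $r\to\infty$ if $r_0=\infty$.

We claim that the rescalings (\ref{fk}) of $\tilde f$ at the points $\xi+iy$ converge to the identity as $y\to0$, and also as $y\to\infty$ if $r_0=\infty$.
The bound (\ref{bloch}) passes to the limit. As in Lemma~\ref{l:blow}, these rescalings are precompact, and the claim holds along sequences where $|\tilde V(\tilde f(\xi+iy))|\to\infty$.
Along sequences where this quantity is bounded, $\tilde f(\xi+y\zeta)/y$ has a conformal limit $\hat f$, and $\psi(yz)/y\to q\,{\rm Im}\,\hat f^{-1}$ on its image.
Since $\W'$ is integrable, this harmonic function is homogeneous of degree one, hence linear. So $\hat f$ is affine, as claimed.

{\bf 3.} {\it The map $\tilde f$ is injective on $\R$.} Call an interval a loop if its two ends have the same image. Suppose a loop exists. Choose nested loops $I_j$, where the length of $I_{j+1}$ is within $1/j$
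of the infimum over all loops in $I_j$. They cannot shrink to a point $\xi$, for rescaling at $\xi+i|I_j|$ would contradict Step 2. So their intersection $I$ is a loop which contains no smaller one.
Then $\tilde f(I)$ is a Jordan curve. Its interior $P$ is disjoint from the unbounded domain $E$.

Every point of $K\cap P$ is connected to $\partial P$ within $K$. So $\psi$ is constant on $K\cap\bar P$, and hence on $P$. By (\ref{lim}), $\tilde V=0$ and $\chi=1$ on $P$.
Again by (\ref{lim}), there is $G\in W^{1,4}_{loc}$ with $\partial G=\tilde V^2$ and $\db G=2F_0\chi$. We may assume that $G=2F_0\bar z$ on $\bar P$.
Then $G\circ\tilde f$ is holomorphic in $\HH$, with derivative $q^2/\tilde f'$, and equals $2F_0\overline{\tilde f}$ on $I$. By reflection, $\tilde f$ is analytic across the interior of $I$, and
$|\tilde f'|^2=q^2/2F_0$ there.

By (\ref{lim}) this is the maximum of $|\tilde f'|^2$ in $\HH$. Hence $\partial_\xi\arg\tilde f'=-\partial_y\log|\tilde f'|\ge0$ in the interior of $I$. That is, $\partial P$ never bends away from $E$.
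This is false at a point of $\partial P$ farthest from the image of the ends of $I$.

If (\ref{3p}) failed, there would be pairs $\xi_k<\xi_k'$ for which the ratio of the two sides blows up. Since $Z$ is injective, $y_k=\xi_k'-\xi_k\to0$, and a limit of the $f_k$ would take equal values at $0$ and $1$.
So (\ref{3p}) holds.

{\bf 4.} {\it The map $\tilde f$ is affine.} The bound on $f_\#d\xi$ in Step 1 shows that $\tilde f(\xi)\to\infty$ as $|\xi|\to\infty$. By (\ref{3p}), it follows that $K=\tilde f(\R)$ and $\{\chi=0\}=E$.
So we can take $r_0=\infty$ in Step 2. By that step and (\ref{3p}), $E$ fills asymptotically half of $B_r$, both as $r\to0$ and as $r\to\infty$.
With $t=\log r$, (\ref{weiss}) gives
$$\frac12\frac{dH}{dt}=\W-\pi F_0+o(1)\quad(|t|\to\infty),\qquad
\Bigl|\frac{d\sqrt H}{dt}\Bigr|^2\le\frac12\frac{d\W}{dt}\,.$$
As $\W$ is bounded, the second relation implies $H=o(|t|)$. The first one then forces $\W\to\pi F_0$ at both ends. Hence $\W$ is constant, $\psi$ is homogeneous, and $\tilde f$ is affine.
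Every limit of the $f_k$ is thus the identity, and $y_k|f''/f'|(\zeta_k)=|f_k''(i)|\to0$. \qed

\begin{lemma}\label{l:hol}
Near $\xi_0$, the function $\log f'$ is $C^{1/5}$ up to the boundary.
\end{lemma}

{\bf Proof. 1.} Let $\alpha=1/5$ and $e(\zeta)=y|f''/f'|$, so that $e\le6$ by Koebe's theorem. We need $e\le Cy^\alpha$. Work in a small half disc centered at $\xi_0$, and let $D(\zeta)$ be the distance from its circular boundary.
Suppose that $\sup e\,(D/\max\{y,\delta\})^\alpha\to\infty$ as $\delta\to0$. Choose points $\zeta_k$ attaining half of these suprema, and put $e_k=e(\zeta_k)$, $L_k=D(\zeta_k)/y_k$.
Then $e_kL_k^\alpha\to\infty$. Hence $y_k\to0$, and $e_k\to0$ by Lemma~\ref{l:flat}. Moreover
$$y\,|f_k''/f_k'|\le Ce_k\max\{1,y\}^\alpha\qquad\hbox{for }|\zeta|\le L_k/2 .$$
Let $R_k=e_k^{-2}$, which is much smaller than $L_k$. Integrating, we find that $v_k=(f_k-\zeta)/e_k$ satisfies $|v_k|\le C(1+|\zeta|)^{1+\alpha}$ for $|\zeta|\le R_k$. Along a subsequence, $v_k\to v$ locally uniformly in
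$\overline\HH$, and $|v''(i)|=1$.

{\bf 2.} Let $\chi_k$ be the function $1_{E_-\cap O}$ in the coordinates of the image of $f_k$. By (\ref{3p}), in the disc $B_{cR_k}$ the curve consists only of a part of $f_k([-R_k,R_k])$.
There $e_k^{-1}(\chi_k-1_{\C\setminus\HH})$ is supported in $\{|{\rm Im}\,w|\le Ce_k(1+|w|)^{1+\alpha}\}$, and it converges to the measure ${\rm Im}\,v(x)\,dx$ on $\R$.
The difference of the kernels of $\SS$ at two fixed points is $O(|w|^{-3})$, so the exterior of this disc contributes $O(R_k^{-1})=o(e_k)$. For $\zeta\in\HH$ we obtain, by residues,
\begin{align*}
e_k^{-1}\bigl(\SS\chi_k(f_k(\zeta))-\SS\chi_k(i)\bigr)&\to-\frac1\pi\int_\R{\rm Im}\,v(x)\Bigl(\frac1{(\zeta-x)^2}-\frac1{(i-x)^2}\Bigr)dx\\
&=-\bigl(v'(\zeta)-v'(i)\bigr).
\end{align*}

{\bf 3.} By (\ref{3p}), the two sides $E_\pm$ are locally quasidiscs, hence Sobolev extension domains \cite{Jo}. Since $W\in L^4_{loc}$, the potential $\phi$ is $C^{1/2}$ on each side.
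Let $F_k$ be the value of $F$ at $z_k=f(\xi_k)$. Then $a\phi=F_k1_{E_-}+{\rm const}+O(|z-z_k|^{1/2})$.

Evaluate (\ref{rep}) at $f(\xi_k+y_k\zeta)$ and at $f(\zeta_k)$, subtract, and multiply by $f'(\zeta_k)^2/|f'(\zeta_k)|^2$. With $V_k=|V(f(\zeta_k))|$ and $V(f)=-Q/f'$, this gives
$$V_k^2\bigl(f_k'(\zeta)^{-2}-1+O(y_k^{3/4})\bigr)=2F_k\bigl(\SS\chi_k(f_k(\zeta))-\SS\chi_k(i)\bigr)+O(y_k^{1/2}).$$
Here $y_k^{1/2}\le L_k^{-1/2}=o(e_k)$. Divide by $e_kV_k^2$, and pass to a subsequence on which $2F_k/V_k^2\to\theta$. By (\ref{min}), $\theta\le1$. In the limit,
$(2-\theta)(v'(\zeta)-v'(i))=0$. This contradicts $|v''(i)|=1$. \qed

\subsection{An existence theorem.}

We can now collect the results.

\begin{theorem}\label{t:main}
Let $1/2<\mu<1$. Then (\ref{K}) has a solution $Z\in C^\infty(\R;\C)$ with $\dot Z\ne0$. The curve $Z$ is injective and is bounded on $[0,\infty)$, and none of its points is a limit point of $Z(s)$ as $s\to+\infty$.

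Consequently (\ref{SS}) solves the Birkhoff--Rott equation (\ref{BR}) classically for all $t>0$, $\Gamma>0$, and converges pointwise to Kaden's data (\ref{ID}) as $t\to0$.
The velocity $t^{\mu-1}U(x/t^\mu)$ is locally square integrable, and is a weak solution of the Euler equations on $(0,\infty)\times\R^2$.
\end{theorem}

{\bf Proof. 1.} The global properties of the curve follow from Lemmas~\ref{l:far}, \ref{l:inj} and \ref{l:tail}. By Lemma~\ref{l:lim}, $U\in L^2_{loc}$.
The first identity in (\ref{M}) is the weak form of the Euler equations for a self-similar velocity, tested with divergence free fields.

By Lemma~\ref{l:hol}, the image of $Z$ is a $C^{1,1/5}$ curve. By (\ref{level}), $\Psi$ is $C^{1,1/5}$ along it, and so up to the curve from either side, by Kellogg's theorem.
Hence $\omega=\gamma\,\len$ on the curve, and $\gamma$, $V_\pm$ are H\"older continuous. The relation $\gamma(V_++V_-)\tau=2F$ from (\ref{jump}) now holds everywhere, so $\gamma>0$.
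Since $F\,ds=\gamma\,d\len$, we obtain
$$\dot{\bar Z}=\frac F\gamma\,\bar\tau=\frac{V_++V_-}2\,.$$
By Plemelj's formula this is the equation in (\ref{K}). In particular $Z\in C^{1,1/5}_{loc}$ and $\dot Z\neq0$.

{\bf 2.} Higher regularity follows by an elliptic bootstrap, in the spirit of \cite{Le,Wu}. Write $s'=s+\sigma$ in (\ref{K}), and split the integral by a smooth cutoff near $\sigma=0$.
The part away from $\sigma=0$ is as regular in $s$ as $Z$, because the curve is embedded. Let $Z\in C^{1,\alpha}_{loc}$. The difference quotient $Y=(Z(\cdot+\delta)-Z)/\delta$ is locally bounded and satisfies
$$\dot{\bar Y}(s)={\rm p.v.}\!\int\kappa(s,\sigma)\,\frac{Y(s+\sigma)-Y(s)}{\sigma^2}\,d\sigma+g(s).$$
Here $\kappa$ has compact support in $\sigma$, and $\kappa,g$ are locally bounded in $C^\alpha$, uniformly in $\delta$. Replacing $\kappa(s,\sigma)$ by $\kappa(s,0)$ near $\sigma=0$ produces an error which is bounded from $C^1$ to $C^{\alpha'}$ for $\alpha'<\alpha$.
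The principal part is $\dot{\bar Y}+b(s)|\partial_s|Y$, with $b\in C^\alpha$. As a system for $(Y,\bar Y)$ it is elliptic, since its symbol has determinant of modulus $(1+|b|^2)\xi^2$.
Interior Schauder estimates and interpolation bound $Y$ in $C^{1,\alpha'}_{loc}$, so $Z\in C^{2,\alpha'}_{loc}$. Differentiating in $s$ at fixed $\sigma$ and repeating the argument gives $Z\in C^\infty$. \qed

\end{document}
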